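# Convex bodies under fractional mean curvature flow: contraction to a point and flat singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the analogue of the Gage–Hamilton–Huisken theorem for the fractional mean curvature flow, in every dimension and for every order $s\in(0,1)$. Half of it is true: every convex body becomes smooth and uniformly convex, stays so, and shrinks to a single point. The other half is false for every $s$, however close to $1$: every sufficiently thin body becomes infinitely flat as it disappears. We characterize these bodies, show that they form an open set, and determine their exact asymptotic shape.

## 1. Introduction

Fix $n\ge2$ and $s\in(0,1)$, and put $p=1+s$. The fractional mean curvature of $E\subset\mathbb R^n$ at $X\in\partial E$ is
$$H_E(X)=\mathrm{PV}\!\int\big(1-2\chi_E(X+Z)\big)\,k(Z)\,dZ,\qquad k(Z)=c_0|Z|^{-n-s}.$$
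We choose $c_0$ so that a slab of half-width $\sigma$ has $H=\sigma^{-s}/p$. This only fixes the unit of time.

A *convex body* is a compact convex set with nonempty interior. A *flow* from $K_0$ is a family of compact sets $(K_t)_{0\le t<T}$ such that $K_t$ and $\partial K_t$ are Hausdorff continuous in $t$, and the boundaries move smoothly for $t>0$ with inner normal velocity $H$.

This is the integral curvature flow of Imbert [I] and Caffarelli–Souganidis [CS]. Imbert and Serfaty [IS] approximated it by repeated games, partly in the hope of obtaining qualitative information on its solutions. The basic qualitative fact about classical mean curvature flow is that convex bodies shrink to round points [GH, H]. Julin and La Manna [JL1] wrote that a similar result may be expected for the fractional flow.

**Previous results.**

- Convexity is preserved [CNR], and classical solutions exist for a short time [JL1].
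- The *volume-preserving* flow takes convex sets to balls [CSV2, CN1, JL2].
- For the unconstrained flow, Cabré, Cozzi and Csató [CCC] noted that singularities of convex solutions before extinction had not been excluded.
- The best results on extinction are those of Cesaroni and Novaga [CN2]. Let $s_*(n)=\frac12(\sqrt{n^2+6n+1}-n-1)$. For $s>s_*$, small $C^{2,\eta}$ perturbations of a ball shrink to round points. For $s<s_*$ the ball is unstable. For $s$ near $s_*$ there are nearly spherical self-shrinkers that are not round.

The results of [CN2] concern a neighbourhood of the ball. To my knowledge, two questions remained open. Does a general convex body shrink to a point? (For some local curvature flows it does not [AMZ].) Does Huisken's theorem hold for $s$ close to $1$, where the ball is stable? We answer both.

**Theorem A.** *Every convex body $K$ has a unique maximal flow $(K_t)_{0\le t<T}$, and $T=T(K)<\infty$. For $0<t<T$ the body $K_t$ is smooth and has positive principal curvatures. It shrinks to a single point $X_0$:*
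$$B_{c(T-t)^{1/p}}(X_0)\subset K_t\subset B_{C_K(T-t)^{\frac1p-\frac12}}(X_0).$$
*Moreover, $T(K+L)^{1/p}\ge T(K)^{1/p}+T(L)^{1/p}$ for convex bodies $K,L$. If $U(X)=\sup\{t:X\in K_t\}$ is the arrival time, then $U^{1/p}$ is concave on $K$.*

We say that $K$ *shrinks to a flat point* if there are orthonormal coordinates $(x,y)\in\mathbb R^{n-1}\times\mathbb R$ centred at $X_0$ and a positive definite matrix $A$ such that
$$T-U(x,y)=(1+o(1))\big(\langle Ax,x\rangle+|y|^{1+s}\big)\qquad\text{as }(x,y)\to0.\tag{1.1}$$
In that case $K_t$ has diameter of order $(T-t)^{1/2}$ and width of order $(T-t)^{1/p}$, so its aspect ratio tends to infinity. The rescalings $(T-t)^{-1/p}K_t$ converge to a slab. The singularity is of type II, in the sense that $(T-t)^{s/p}\max H$ is unbounded.

Let $w(K)$ be the minimal width of $K$. Comparison with a slab gives $T(K)\le (w(K)/2)^p$.

**Theorem B.** *There are $L_*,\varepsilon_*>0$, depending only on $n$ and $s$, such that the following are equivalent for every convex body $K$.*

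- (a) *$K$ shrinks to a flat point.*
- (b) *For some $t\in[0,T)$, $K_t$ contains an $(n-1)$-dimensional disc of radius $L_*w(K_t)$.*
- (c) *For some $t\in[0,T)$, $T-t\ge(1-\varepsilon_*)(w(K_t)/2)^p$.*

**Corollary C.**

1. *For every $n\geq 2$ and $s\in(0,1)$, the bodies that shrink to flat points form a Hausdorff-open set containing all sufficiently oblate ellipsoids.*
2. *If $n=2$, either $K$ shrinks to a flat point, or $\operatorname{diam}K_t\le C(s)(T-t)^{1/p}$ for all $t$. Hence $\operatorname{diam}K_t\le C_K\sqrt{T-t}$ always, and this exponent is sharp.*
3. *If $s>s_*(n)$, some ellipsoid shrinks to a point that is neither round nor flat.*

I do not claim that the exponent $\frac1p-\frac12$ in Theorem A is optimal, and I do not classify the limits that are neither round nor flat.

The mechanism behind Theorem B is as follows. A slab has positive fractional curvature, a fact used in [CSV1] to produce neckpinches. The half-thickness $a(x,t)$ of a thin body therefore obeys $\partial_t(a^p)\approx-1$. This produces the horizontal scale $(T-t)^{1/2}$, while diffusion acts only on the smaller scale $(T-t)^{1/p}$.

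**Notation.** Constants $c,C>0$ depend on $n,s$ unless stated otherwise. Balls in $\mathbb R^{n-1}$ are written $B'$. We write convex bodies as $\{-u^-(x)\le y\le u^+(x)\}$ with $u^\pm$ concave, and set $a=\frac12(u^++u^-)$ and $b=\frac12(u^+-u^-)$. We fix
$$\beta=\tfrac14\min(s,1-s),\qquad\alpha=s+\beta,\qquad\delta=\frac{s}{8n},\qquad\Gamma(x)=(1+|x|^2)^{-\frac{n+s}2}.$$

## 2. Minkowski sums of solutions

If $E\subset F$ and the boundaries touch at $X$, then
$$H_E(X)=H_F(X)+2\int_{F\setminus E}k(Y-X)\,dY.\tag{2.1}$$
For convex $K$ let $\ell(X,\omega)=\max\{\tau:X+\tau\omega\in K\}$. Taking for $F$ the supporting half-space with outer normal $\nu$, we get
$$H_K(X)=\frac{2c_0}s\int_{\{\omega\in S^{n-1}:\ \omega\cdot\nu<0\}}\ell(X,\omega)^{-s}\,d\omega>0.\tag{2.2}$$
If $K_t$ is a flow, so is $\Lambda K_{t/\Lambda^p}$ for every $\Lambda>0$.

**Lemma 2.1.** *Let $K^1,\dots,K^m,L$ be flows starting from convex bodies. Let $\lambda_i>0$ and $\sum\lambda_iK^i_0\subset L_0$. If $t^{1/p}=\sum\lambda_it_i^{1/p}$ and the flows are defined at these times, then*
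$$\sum\lambda_i\operatorname{conv}K^i_{t_i}\subset L_t .$$

*Proof.* By continuity we may assume $t_i>0$. After dilating $L$ slightly, we may also assume that the initial sum lies in the interior of $L_0$. Put $\theta_i=t_i/t$ and $M_\tau=\sum\lambda_i\operatorname{conv}K^i_{\theta_i\tau}$, and fix $\varepsilon\in(0,1)$.

Suppose that $M_\tau$ first touches $\partial L_{(1-\varepsilon)\tau}$ at a time $\tau\le t$, at a point $X$ with outer normal $\nu$. Splitting the $\lambda_i$ and repeating flows if necessary, write $X=\sum\lambda_iX_i$ with $X_i\in K^i_{\theta_i\tau}$. Since $M_\tau$ is convex, $\nu$ is a supporting normal of $M_\tau$ at $X$, and hence of each summand at $X_i$.

Let $H_i$ and $H_L$ be the curvatures of the flows at $X_i$ and $X$. Following the points $X_i$ backwards along their normal trajectories gives
$$0<\sum\lambda_i\theta_iH_i\le(1-\varepsilon)H_L.$$
Let $\ell_i(\omega)$ be the chord lengths of the convex hulls from $X_i$. The chord of $M_\tau$ from $X$ has length at least $\sum\lambda_i\ell_i$. By Hölder's inequality,
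$$1=\Big(\sum\lambda_i\theta_i^{1/p}\Big)^p\le\Big(\sum\lambda_i\theta_i\ell_i^{-s}\Big)\Big(\sum\lambda_i\ell_i\Big)^s .$$
So (2.1) and (2.2) give $H_L\le\sum\lambda_i\theta_iH_i$, a contradiction. Now let $\varepsilon\to0$. ∎

The case $m=1$ gives uniqueness, comparison and preservation of convexity. In particular, flows from convex bodies are decreasing. See [BL] for related concavity principles for local flows.

The next bound is of the type introduced by Tso [T]; compare [CSV2].

**Lemma 2.2.** *If $B_\sigma(Y)\subset K_t$ and $t\ge\sigma^p$, then $H(X)\le C\sigma^{-p}(X-Y)\cdot\nu(X)$ on $\partial K_t$.*

*Proof.* The ball $B_\sigma(Y)$ shrinks homothetically, with lifetime $4t_1=c\sigma^p\le\sigma^p$. We have $(1-\lambda)K_{t-t_1}+\lambda \overline B_\sigma(Y)\subset K_{t-t_1}$. Apply Lemma 2.1 with the times $t_1$ and $2t_1$. For small $\lambda$ it gives $(1-\lambda)X+\lambda Y\in K_{t+c\lambda\sigma^p}$. Differentiate at $\lambda=0$. ∎

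## 3. Smoothness up to extinction

### 3.1 Graph formulas

Fix a smooth nondecreasing $\zeta$ with $\zeta=0$ on $[0,\frac12]$ and $\zeta=1$ on $[1,\infty)$. For $0<l\le\rho$ put
$$g(\tau)=c_0p\int_\tau^\infty\zeta(\xi/\rho)\,\xi^{-p-1}d\xi,\qquad k_2(Z)=|Z|^{1-n}g(|Z|)\,\zeta(|Z|/l),\qquad k_1=k-k_2 .$$
With $\tau=|Z|$ we have $\tau^{n-1}k_1=(c_0\tau^{-p}-g)+g\,(1-\zeta(\tau/l))$. Hence $k_1$ is nonnegative and radially nonincreasing. It equals $k$ on $B_{l/2}$ and vanishes outside $B_\rho$. Also
$$|D^jk_i|\le C_j|Z|^{-n-s-j},\qquad |D^jk_2|\le C_j\rho^{-p}(l+|Z|)^{1-n-j}.\tag{3.1}$$
The function $G=(1-2\chi_K)*k_2$ is smooth on $\mathbb R^n$.

Suppose that $u^\pm$ are smooth near $\overline{B'_\rho(x)}$, and put
$$\Delta=u^+(x)-u^+(x+z),\qquad\Sigma=u^+(x)+u^-(x+z).$$
Integrating along vertical lines gives, at the point $(x,u^+(x))$,
$$H=2\,\mathrm{PV}\!\int\Big[\int_0^\Delta k_1(z,y)\,dy+\int_\Sigma^\infty k_1(z,y)\,dy\Big]dz+G(x,u^+).\tag{3.2}$$
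For a unit vector $e\in\mathbb R^{n-1}$ let $\mu^\pm=-u^\pm_{ee}\ge0$. We may differentiate (3.2) in $x$ after pairing $z$ with $-z$. This gives
$$\begin{aligned}H_{ee}={}&2\,\mathrm{PV}\!\int\Big[k_1(z,\Delta)\big(\mu^+(x+z)-\mu^+(x)\big)+\partial_yk_1(z,\Delta)\Delta_e^2\Big]dz\\&+2\int\Big[k_1(z,\Sigma)\big(\mu^-(x+z)+\mu^+(x)\big)-\partial_yk_1(z,\Sigma)\Sigma_e^2\Big]dz+\partial_{ee}\big[G(x,u^+)\big].\end{aligned}\tag{3.3}$$
The $\Sigma$-terms vanish if the lower graph is at distance more than $\rho$. With $W=\sqrt{1+|Du^+|^2}$, the flow reads
$$\partial_tu^+=-WH,\qquad\partial_t\mu^+=(WH)_{ee}.\tag{3.4}$$
In particular, $\partial_t\mu^+\ge H_{ee}$ at a point where $Du^+=0$.

### 3.2 A local estimate

We use two known results.

**Short-time existence** [JL1]. If $E$ is bounded and $\partial E$ is $C^{1,1}$, a flow from $E$ exists for some time $\tau>0$. The same $\tau$ works for all sets close enough to $E$ in $C^{1+\alpha}$.

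**Schauder estimate** [MP]. Let $m(x,z,t)$ be measurable, bounded between positive constants, and uniformly $C^\beta$ in $x\in\mathbb R^{n-1}$. Let $v$ be smooth and compactly supported in $\mathbb R^{n-1}\times[0,1]$, with $v(\cdot,0)=0$ and
$$v_t-\int\big[v(x+z)-v(x)-Dv(x)\cdot z\big]\frac{m\,dz}{|z|^{n+s}}=f.\tag{3.5}$$
Then $\sup_t\|v\|_{C^{1+\alpha}}\le C\sup_t\|f\|_{C^\beta}$, where $C$ also depends on the bounds for $m$.

The next lemma localizes the regularity scheme of [JL2].

**Lemma 3.1.** *Let $B_\sigma(Y)\subset K_t$ and $t\ge2\sigma^p$. Let $X\in\partial K_t$ satisfy $|X-Y|\le\Lambda\sigma$. Rescale so that $\sigma=1$. Then, in a ball of radius $c(\Lambda)$ about $X$, $\partial K_t$ is a graph with $C^{2+\alpha}$ norm at most $C(\Lambda)$, and $H+|\nabla H|\le C(\Lambda)$.*

*Proof.* Constants may depend on $\Lambda$. Take $Y=0$, put $X$ on the positive $y$-axis, and consider $u=u^+$ at times in $[t-1,t]$. Lemma 2.2 gives $-u_t(0)\le Cu(0)$, so $u(0)\le C$ at these times. Since $u$ is concave and $B_1\subset K_t$, we get $\frac12\le u\le C$ and $|Du|\le C$ on $B'_{3/4}$. Lemma 2.2 then gives $H\le C$ there.

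For $x\in B'_{5/8}$, the function $\varphi(z)=u(x)+Du(x)\cdot z-u(x+z)$ is convex and nonnegative. By (2.1), $\int_{B'_{1/8}}\varphi|z|^{-n-s}dz\le C$. The supremum of $\varphi$ on $B'_\tau$ is at most a constant times its mean on $B'_{2\tau}$, hence at most $C\tau^{1+s}$. Therefore $\|u\|_{C^{1+s}(B'_{1/2})}\le C$.

Take $l=\rho=\frac18$, so that the $\Sigma$-terms are absent. By (3.2) and (3.4), $q=u_e$ satisfies on $B'_{1/4}$
$$q_t=\int\big[q(x+z)-q(x)-Dq\cdot z\big]\frac{m\,dz}{|z|^{n+s}}+V\cdot Dq-W\partial_e[G(x,u)],$$
where
$$m=2W|z|^{n+s}k_1(z,\Delta),\qquad V=\mathrm{PV}\!\int \frac{z\,m\,dz}{|z|^{n+s}}-\frac HW\,Du.$$
The coefficient $m$ is bounded in $C^s_x$ and is bounded below for $|z|\le c$.

Let $\gamma=s+2\beta<1$. Pair $z$ with $-z$ in the integrals defining $V$ and $H$. Apart from the factor $W$, each integrand becomes $|z|^{1-n-s}$ times an expression
$$F\big(z,\Delta(z)/|z|\big)-F\big(z,-\Delta(-z)/|z|\big),$$
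with $F$ uniformly Lipschitz in its second argument. This expression is bounded by $C[Du]_\gamma|z|^\gamma$, and its $C^\gamma_x$ seminorm is at most $C[Du]_\gamma$. So its $C^\beta_x$ norm is at most $C[Du]_\gamma|z|^{s+\beta}$. Consequently, locally, $\|V\|_{C^\beta}\le C(1+\|u\|_{C^{1+\gamma}})$.

For $\frac18\le\theta\le\frac14$ let $N(\theta)$ be the supremum over times in $[t-\theta,t]$ of $1+\|u\|_{C^{2+\alpha}(B'_\theta)}$. Given $\theta<\theta'$, choose a cutoff $\chi$ equal to $1$ on the $\theta$-cylinder and supported in the $\frac{\theta+\theta'}2$-cylinder. Extend $m$ in $x$ by projection onto $\overline{B'_{1/4}}$, and add $\mathbf 1_{\{|z|>c\}}$ to it. Then $v=\chi q$ solves an equation of the form (3.5).

The right side consists of $\chi V\cdot Dq$ and of commutator and far-field terms. The $C^\beta$ norms of the latter are controlled by $\|u\|_{C^{2+\beta}(B'_{\theta'})}$ and by the $C^{1+s}$ bound. Hence, with norms on $B'_{\theta'}$,
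$$\|f\|_{C^\beta}\le \frac{C}{(\theta'-\theta)^{C}}\,(1+\|u\|_{C^{1+\gamma}})(1+\|u\|_{C^{2+\beta}})\le \frac{C}{(\theta'-\theta)^{C}}\,N(\theta')^{\frac{1-s+3\beta}{1+\beta}}.$$
The last step is interpolation between $C^{1+s}$ and $C^{2+\alpha}$. The exponent is less than $1$, because $2\beta<s$.

The Schauder estimate and Young's inequality now give $N(\theta)\le\frac12N(\theta')+C(\theta'-\theta)^{-C}$. The standard iteration lemma yields $N(\frac18)\le C$. Since $\alpha>s$, differentiating (3.2) once bounds $\nabla H$. ∎

From now on, $r=r(t)=(T-t)^{1/p}$ and $K_T=\bigcap_{t<T}K_t$.

**Proposition 3.2.** *Every convex body has a unique maximal flow, with $T<\infty$. Both $T(K)$ and $K_t$, for $t<T$, depend continuously on $K$. For $t\le t'\le T$,*
$$w(K_t)\le Cr(t),\qquad K_{t'}+B_{c(r(t)-r(t'))}\subset K_t.\tag{3.6}$$

*Proof.* First let $\partial K$ be $C^{1,1}$. Comparison with a ball gives $T<\infty$. If the inradius stayed bounded below, Lemma 3.1 would make $K_t$ converge in $C^2$ as $t\to T$. Short-time existence would then extend the flow. So the inradius tends to $0$, and therefore $T(K)$ is monotone under inclusion.

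Comparison with an inscribed ball bounds the inradius of $K_t$ by $Cr$. The width of a convex body is comparable to its inradius, so $w(K_t)\le Cr$. A fixed proportion of the chords from any boundary point have length at most $2w(K_t)$. Thus (2.2) gives $H\ge cr^{-s}$, and integration in time gives the inclusion in (3.6).

For general $K$, take smooth convex bodies $K^j\to K$, with $0$ interior to $K$. For any $\Lambda>1$ and large $i,j$ we have $K^j\subset\Lambda K^i$. Hence
$$T(K^j)\le\Lambda^pT(K^i),\qquad K^j_t\subset\Lambda K^i_{t/\Lambda^p}.$$
Together with Lemma 2.2 and (3.6), this shows that $T(K^j)$ converges to some $T$, and that $K^j_t$ converges to some $K_t$ for $t<T$. It also shows that $K_t\to K$ as $t\to0$.

By Lemma 3.1, $K_t$ is $C^{2+\alpha}$ for $0<t<T$. The same comparison with dilates identifies its maximal flow with $K_{t+\,\cdot}$. So the limit is a flow and satisfies (3.6). The same comparison also gives continuous dependence. ∎

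## 4. Contraction to a point

**Lemma 4.1.** *Let $K$ be a smooth convex body, $X\in\partial K$, and $e$ a unit vector such that*
$$|\nu(Y)\cdot e|\le\kappa|Y-X|+M|Y-X|^{1+\alpha}\quad\text{for all }Y\in\partial K.$$
*Suppose that $X'=X-2l\nu(X)$ lies in $K$, at distance more than $l$ from $\partial K$. Then $|DG(X)|\le C\rho^{-p}(1+\log(\rho/l))$. Moreover, with $\ell=\ell(X',\omega)$,*
$$G_{ee}(X)\ge2c_0p\int_{\{\ell\ge\rho\}}\ell^{-p-1}(\partial_e\ell)^2d\omega-C\rho^{-p}(\kappa+Ml^\alpha).$$

*Proof.* We have $DG(X)=2\int_{\partial K}k_2(X-Y)\nu(Y)\,dY$. By convexity, $\partial K$ has area at most $C\tau^{n-1}$ in any ball of radius $\tau$. So (3.1) gives the first bound. It also gives
$$|G_{ee}(X)-G_{ee}(X')|\le Cl\rho^{-p}\int_{\partial K}\frac{|\nu(Y)\cdot e|\,dY}{(l+|Y-X|)^{n+1}}\le C\rho^{-p}(\kappa+Ml^\alpha).$$
Near $X'$, polar coordinates give $G=\mathrm{const}+2\int_{S^{n-1}}F(\ell(\cdot,\omega))\,d\omega$, where $F(\ell)=\int_\ell^\infty g$. The function $\ell(\cdot,\omega)$ is smooth and concave in the interior of $K$. The function $F$ is convex and decreasing, and $F''(\ell)=c_0p\,\ell^{-p-1}$ for $\ell\ge\rho$. Differentiating twice proves the claim. ∎

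**Lemma 4.2.** *All principal curvatures of $K_t$ are positive for $0<t<T$.*

*Proof.* Suppose that the principal curvature in a direction $e$ vanishes at $X$. Use coordinates in which $Du^+=0$ at $X$. Then $\mu^+\ge0$ has an interior zero in space-time, so $0=\partial_t\mu^+\ge H_{ee}$.

Let $Y$ be a boundary point with $\nu(Y)=e$. The ray from $X$ to $Y$ is transversal to $\partial K_t$ at both points. For nearby rays, $\partial_e\ell=-(\nu\cdot e)/(\nu\cdot\omega)$ stays away from zero, where $\nu$ is the normal at the exit point. So the integral term in Lemma 4.1 is at least some $c_1>0$ for all small $\rho$ and $l$.

For small $\rho$ the $\Sigma$-terms in (3.3) are absent. The first term is nonnegative, and $|\partial_yk_1(z,\Delta)|\Delta_e^2\le C|z|^{2-n-s}$. With constants depending on $K_t$, we get
$$H_{ee}\ge c_1-C\rho^{1-s}-C\rho^{-p}l^\alpha.$$
This is positive if we choose first $\rho$ and then $l$ small, a contradiction. ∎

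**Proof of Theorem A.** The two concavity statements follow from Lemma 2.1 and Proposition 3.2. It remains to prove the outer inclusion, since the inner one is contained in (3.6).

Restart the flow at a positive time and put the origin in $K_T$. By Lemma 4.2, the support function $h$ of $K_0$ is smooth and positive. So there is $M$ such that, for the rotation $O_\theta$ by a small angle $\theta$ in any 2-plane,
$$\tfrac12(h\circ O_\theta+h\circ O_{-\theta})\le\Lambda h,\qquad\Lambda=1+M\theta^2.$$
Lemma 2.1 gives
$$\tfrac12O_\theta K_t+\tfrac12O_{-\theta}K_t\subset\Lambda K_{t/\Lambda^p}.\tag{4.1}$$
Let $X\in K_t$. Since $0\in K_t$, the convex set on the right contains $0$ and all the points $\frac12O_{\pm\theta}X$. Its width is therefore at least $c\theta|X|$. By (3.6),
$$\theta|X|\le C_K(T-t+\theta^2)^{1/p}.$$
Take $\theta=\sqrt{T-t}$. Then $|X|\le C_K(T-t)^{\frac1p-\frac12}$, which tends to $0$ because $p<2$. ∎

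We record a by-product. Expanding the support functions in (4.1) to second order in $\theta$ bounds the radii of curvature of $K_t$ by $C_K(1+\max H)$. By Lemma 2.2 and (3.6), the least principal curvature satisfies
$$\kappa_{\min}\ge c_K\,r^p\qquad\text{for }t\text{ near }T.\tag{4.2}$$

## 5. Thin bodies

Let $E_L=\{L^{-2}|x|^2+y^2\le1\}$, with $L$ large.

**Lemma 5.1.** *If $K\supset\sigma_0E_L$, then $K_t\supset\sigma(t)E_L$ as long as $\sigma(t)^p:=\sigma_0^p-(1+CL^{-s/2})t$ is positive. In particular, the flow exists for that long.*

*Proof.* At a boundary point of $E_L$ with normal $\nu=(\nu',\nu_n)$, the support function is $h=(L^2|\nu'|^2+\nu_n^2)^{1/2}\ge1$. The chord lengths are $2|\omega\cdot\nu|/(hQ(\omega))$, where $Q(\omega)=L^{-2}|\omega'|^2+\omega_n^2$. So (2.2) gives
$$H=c'h^s\int_{S^{n-1}} Q(\omega)^s|\omega\cdot\nu|^{-s}d\omega,\qquad c'\int_{S^{n-1}}|\omega_n|^sd\omega=\frac1p.$$
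Change variables by a rotation of size $O(|\nu'|)$ taking $e_n$ to $\pm\nu$. This yields
$$pH\le h^s\big(1+C(|\nu'|+L^{-2})^s\big).$$
If $|\nu'|\le L^{-1/2}$, then $pH<(1+CL^{-s/2})h$. Otherwise $h\ge\sqrt L$, and $pH\le Ch^s<h$. Thus $\sigma(t)E_L$ moves inwards strictly faster than its curvature. By (2.1) it cannot make a first contact with $\partial K_t$ from inside. ∎

The next lemma makes the law $\partial_t(a^p)\approx-1$ precise, up to the disappearance of each vertical fibre.

**Lemma 5.2.** *Let $X_0=0$, $t_0>0$ and $r=r(t_0)$. Suppose that $K_{t_0}\supset B'_{Lr}\times\{0\}$, with $L$ large. Then at time $t_0$ we have $cr\le u^\pm\le Cr$ and $|Du^\pm|\le C/L$ on $B'_{3Lr/4}$. For $(x,y)\in K_{t_0}$ with $|x|\le Lr/2$,*
$$T-U(x,y)=r^p-a(x)^p+|y-b(x)|^p+O(L^{-2\delta}r^p),\tag{5.1}$$
*where $a$ and $b$ are taken at time $t_0$.*

*Proof.* Scale so that $r=1$. By (3.6), $K_{t_0}$ contains $B_c$ and has inradius at most $C$. Since it contains the disc, $c\le u^\pm(0)\le C$. Concavity gives the first assertions.

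Fix $|x_1|\le L/2$, and let $a_1=a(x_1)$ and $b_1=b(x_1)$ at time $t_0$. Then $K_{t_0}$ contains $(x_1,b_1)+(a_1-CL^{-1/2})E_{\sqrt L}$. By Lemma 5.1,
$$K_t\supset(x_1,b_1)+\sigma(t)E_{\sqrt L},\qquad\sigma(t)^p=a_1^p-(t-t_0)-CL^{-s/4}.\tag{5.2}$$
This gives the lower bound on $U$ in (5.1).

Let $t_1$ be the time at which $\sigma=L^{-1/4}$. For $t\le t_1$, (5.2) and concavity give $|Du^\pm(x_1,t)|\le CL^{-1/4}$. Consider a chord from either end of the fibre over $x_1$. It ends no later than where it meets the tangent plane at the other end. So
$$1/\ell\ge(|\omega_n|-CL^{-1/4})_+/(2a).$$
By (2.2), $H\ge(1-CL^{-s/4})a^{-s}/p$ at both ends. Hence $\partial_t(a^p)\le-1+CL^{-s/4}$ at $x_1$, and so $a(x_1,t)\le\sigma(t)+CL^{-s/8}$.

The fibre has length $2a$ and contains $[b_1-\sigma,b_1+\sigma]$. For $t\le t_1$ it therefore lies in $\{|y-b_1|\le\sigma(t)+CL^{-s/8}\}$. This proves the upper bound in (5.1) with $\min(U,t_1)$ in place of $U$.

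Finally, if $U(x_1,y)>t_1$, then (3.6) puts a ball of radius $c(U-t_1)$ about $(x_1,y)$ inside $K_{t_1}$. So $U-t_1\le Ca(x_1,t_1)\le CL^{-s/8}$. Since $2\delta\le s/8$, the proof is complete. ∎

**Lemma 5.3.** *For every $L$ there is $\varepsilon>0$ with the following property. If $T(K)\ge(1-\varepsilon)(w(K)/2)^p$, then $K_{T/2}$ contains an $(n-1)$-disc of radius $L\,r(T/2)$ centred at $X_0$.*

*Proof.* It suffices to treat a sequence $K^j\subset\{|y|<1\}$ with $T_j\to1$ and extinction points $(0,y_j)$, where $y_j\ge0$. Put $\sigma(t)=(1-t)^{1/p}$. Comparison with a slab gives $K^j_t\subset\{|y|<\sigma(t)\}$, so $y_j\to0$.

We claim that every compact subset of $\{|y|<1\}$ lies in $K^j$ for large $j$. Given the claim, the lemma follows from Lemma 5.1 applied to $(0,y_j)+0.99E_{L'}$ with $L'$ large.

Suppose that the claim fails. By separation, there is a fixed closed ball $B\subset\{|y|<1\}$ that misses $K^j$ along a subsequence. Put
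$$\varphi(x,t)=\sigma(t)-\theta(t)\Gamma(x),\qquad\theta'=c_1(t_1-t)_+-C_1\theta,\qquad\theta(0)=0.$$
Choose $t_1$ and $c_1$ so small that $B\subset\{|y|<\sigma-\theta\}$ for $t\le t_1$. Let $t^*<1$ be the first time at which $\theta=2\sigma$.

The subgraph of $\varphi$ has curvature at least $-C\theta\Gamma(x)$. To see this, use the first term of (3.2) with the full kernel $k$. For $|z|\le1$ use $|D^2\Gamma|\le C\Gamma$, and for $|z|\ge1$ use $\Gamma(x+z)-\Gamma(x)\ge-\Gamma(x)$.

Suppose that $K^j_t$ first touches the graph of $\varphi$ from below at a time $t\in(0,t^*]$. The half-space $\{y<-\sigma\}$ lies in the subgraph, misses $K^j_t$, and is within distance $2\sigma$ of the contact point. For $t\le t_1$, the ball $B$ is a further part of the subgraph that misses $K^j_t$. So (2.1) gives
$$H\ge\frac{\sigma^{-s}}p+\big(c_B\mathbf 1_{\{t\le t_1\}}-C\theta\big)\Gamma>-\sigma'+\theta'\Gamma=-\varphi_t,$$
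provided $c_1<c_B$ and $C_1>C$. But a first contact requires $H\le WH\le-\varphi_t$.

Thus $K^j_{t^*}$ lies below the graph whenever $T_j>t^*$. This is impossible, because $\varphi(0,t^*)<0\le y_j$. ∎

## 6. The flat regime

Throughout this section $X_0=0$.

### 6.1 The equation for the Hessian

Suppose that, at a time $t\ge T/2$,
$$|u^\pm-r|\le MR^{-\delta}r\ \text{ on }B'_D,\qquad D\ge Rr/M,\tag{6.1}$$
where $R$ is large depending on $M$. In this subsection constants may depend on $M$. Take $l=\rho=R^{3/4}r$. For a pair of functions $v=(v^+,v^-)$ define
$$\begin{aligned}(\mathcal Lv)^+(x)={}&2W\,\mathrm{PV}\!\int k_1(z,\Delta)\big(v^+(x+z)-v^+(x)\big)dz\\&+2W\int k_1(z,\Sigma)\big(v^-(x+z)-v^+(x)\big)dz-\frac HWDu^+\cdot Dv^+ .\end{aligned}$$
Define $(\mathcal Lv)^-$ symmetrically. We identify a scalar function $\varphi$ with the pair $(\varphi,\varphi)$.

**Lemma 6.1.** *Assume (6.1). On $B'_{D/2}$ we have $|Du^\pm|\le CR^{-1-\delta}$ and $r|D^2u^\pm|\le CR^{-\delta}$. For $x\in B'_{D/4}$, the pair $m^\pm=-r^su^\pm_{ee}$ satisfies*
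$$|\partial_tm-\mathcal Lm|\le Cr^{-p}R^{-\delta}\Big(r^{s-1}R^{-2-\delta}+r^s\max_\pm\sup_{B'_r(x)}|D^2u^\pm|\Big).\tag{6.2}$$
*At such points $\mathcal L$ has the following properties.*

- **(L1)** *Suppose that $v\ge0$ on $B'_\rho(x)$ and that one component vanishes at $x$. Then that component of $\mathcal Lv(x)$ is at least $c\int_{|z|<\rho/4}(r+|z|)^{-n-s}v^+(x+z)\,dz\ge0$.*
- **(L2)** *For scalar $\varphi$, $|\mathcal L\varphi(x)|\le Cr^{-p}\sup_{B'_\rho(x)}(r|D\varphi|+r^2|D^2\varphi|)$.*
- **(L3)** *If $r\le1$, then $\mathcal L\Gamma\ge-Cr^{-s}\Gamma$.*

*Proof.* Scale so that $r=1$. Concavity gives the gradient bound, on $B'_{3D/4}$. Lemma 3.1 bounds $u^\pm$ locally in $C^{2+\alpha}$, and bounds $H$ and $DH$. Interpolation gives $|D^2u^\pm|\le CR^{-\alpha/(1+\alpha)}\le CR^{-\delta}$.

Let $S$ be the supremum in (6.2). We expand $\partial_t\mu^+=WH_{ee}+2W_eH_e+W_{ee}H$ using (3.3), and estimate the terms that are not part of $\mathcal L\mu$.

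First, $|W_e|\le CR^{-1}S$ and $W_{ee}=-Du^+\cdot D\mu^+/W+O(S^2)$.

Next, the term containing $\Sigma_e^2$ is $O(R^{-2-2\delta})$. So is the part $|z|\ge1$ of the term containing $\Delta_e^2$. For $|z|\le1$, pair $z$ with $-z$ and use that $\partial_yk_1$ is odd in $y$. The paired integrand is bounded by
$$C|z|^{-n-s-1}\big(S^3|z|^3+R^{-1}S|z|^{2+\alpha}\big).$$
Its integral is $O(R^{-\delta}S)$, because $\alpha>s$.

The body lies between its two tangent planes over $x$. Hence its volume in a ball of radius $\tau\ge\rho/2$ about $(x,u^+(x))$ is at most $C\tau^n/\rho$. It follows that $|D^jG|\le C\rho^{-1-s-j}$ for $j=1,2$. So the $G$-term is $O(R^{-9/4}+R^{-1}S)$.

The remaining term is $4W\mu^+\int k_1(z,\Sigma)\,dz$. Differentiating the curvature of a slab with respect to its width gives
$$4\int k(z,2)\,dz=s/p.\tag{6.3}$$
So this term equals $(s/p+O(R^{-\delta}))\mu^+$. Since $(r^s)'=-\frac sp\,r^{s-p}$, (6.2) follows.

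Property (L1) holds because $k_1=k$ on $B_{\rho/2}$. For (L2), pair $z$ with $-z$ in the singular integral when $|z|\le r$, and use the Lipschitz bound on $\varphi$ in all other terms. The same computation proves (L3), using $|D\Gamma|+|D^2\Gamma|\le C\Gamma$ and $\Gamma(x+z)-\Gamma(x)\ge-C|z|\Gamma(x)$. ∎

### 6.2 Flatness improves

**Proposition 6.2.** *There is $L_0=L_0(n,s)$ with the following property. Suppose that $K_{T/2}$ contains an $(n-1)$-disc of radius $L_0\,r(T/2)$ centred at $0$. Put*
$$R(t)=r^{-\frac{1-s}{2+\delta}},\qquad D(t)=c_*R(t)\,r.$$
*Then there are fixed coordinates, and constants $c_*,C$ depending on the solution, such that for $t$ near $T$*
$$|u^\pm-r|\le CR^{-\delta}r,\qquad|D^2u^\pm|\le Cr^{-s}\qquad\text{on }B'_{D(t)}.\tag{6.4}$$

*Proof.* For a number $R$, let $P(t,R)$ be the statement that all principal curvatures of $\partial K_t\cap B_{Rr}$ are at most $R^{-2-\delta}/r$. Given $R_0$, Lemmas 5.2 and 3.1 and interpolation give $P(T/2,R_0)$ if $L_0$ is large enough.

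We will find $\lambda\in(0,1)$, $C_2$ and $R_0$ with the following property. If $t\ge T/2$, $R\ge R_0$ and $P(t,R)$ holds, then $P(t',R')$ holds, where
$$r(t')=\lambda r(t),\qquad (R')^{-2-\delta}=(1+C_2R^{-\delta})\,\lambda^{1-s}R^{-2-\delta}.\tag{6.5}$$
Scale so that $r(t)=1$, and put $\varepsilon=R^{-2-\delta}$.

*Step 1: heights.* Put the boundary point nearest to $0$ on the positive $y$-axis. Then $c\le u^+(0)\le C$ and $Du^+(0)=0$. By the curvature bound, $u^+$ is defined on $B'_{R/2}$, and $|u^+-u^+(0)|\le \varepsilon R^2=R^{-\delta}$ there.

The convex hull of this graph and $B_c$ contains $B'_{2D}\times\{0\}$, where $D=c_1R$ and $c_1=c_1(n,s)$ is small. So Lemma 5.2 applies. It shows that both graphs over $B'_D$ lie in $B_R$ and have slope $O(1/R)$. Hence $|D^2u^\pm|\le(1+CR^{-2})\varepsilon$ on $B'_D$.

Use (5.1) together with $U\le T$ and $U(0)=T$. We get
$$a\le1+CR^{-\delta}\ \text{ on }B'_D,\qquad a(0)\ge1-CR^{-\delta},\qquad|b(0)|\le CR^{-\delta}.$$
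Also $a(x)\ge2a(0)-a(-x)-C\varepsilon R^2$. Therefore $a=1+O(R^{-\delta})$ and $b=u^+-a=O(R^{-\delta})$ on $B'_D$.

Now (5.1) reads $T-U=|y|^p+O(R^{-\delta})$. So (6.1) holds at all times in $[t,t']$, with $M$ depending only on $n,s,\lambda$.

*Step 2: Hessians.* Put $\rho_0=R^{3/4}$ and, for $\tau\in[t,t']$,
$$\varphi(x,\tau)=e^{C_1R^{-\delta}(\tau-t)}\Big[(1+R^{-\delta})\varepsilon+\exp\frac{\sqrt{\rho_0^2+|x|^2}-D/4}{\rho_0}\Big].$$
For every unit vector $e$, we have $m^\pm<\varphi$ on $B'_{D/2}$ at time $t$. The same holds at all times where $D/4\le|x|\le D/2$, because there $m^\pm<1\le\varphi$.

Consider a first contact, over all $e$ and both signs. By (L1) and (L2), $\mathcal Lm\le\mathcal L\varphi\le C\varphi/\rho_0$ there. The right side of (6.2) is at most $CR^{-\delta}\varphi$. On the other hand, $\partial_\tau m\ge\partial_\tau\varphi=C_1R^{-\delta}\varphi$. This is a contradiction if $C_1=C_1(\lambda)$ is large.

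Hence $r^s|D^2u^\pm|\le(1+C_2R^{-\delta})\varepsilon$ on $B'_{D/8}\times[t,t']$. Fix $\lambda$ with $\sqrt\lambda\le c_1/8$. Then $\lambda R'\le\sqrt\lambda\,R\le D/8$, which proves $P(t',R')$.

*Step 3: iteration.* For $R_0$ large, iterating (6.5) gives times $t_j$ and numbers $R_j$ that grow geometrically. The product $\prod(1+C_2R_j^{-\delta})$ converges, so $R_j^{-2-\delta}$ is comparable to $r(t_j)^{1-s}$.

At a boundary point nearest to $0$ the normal is radial. By the gradient bound in Lemma 6.1, consecutive vertical axes therefore make an angle $O(R_j^{-1-\delta})$. So the axes converge, and the limit makes an angle $O(R_j^{-1-\delta})$ with the $j$-th one. Rotating the estimates of Steps 1 and 2 into the limiting coordinates gives (6.4). ∎

For the rest of this section we assume (6.4), and constants may depend on the solution. Note that $r^{s-1}R^{-2-\delta}=1$, that $R\to\infty$, and that $D$ decreases to $0$.

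### 6.3 Convergence of the Hessian

**Proposition 6.3.** *There is a symmetric matrix $A\geq0$ such that $\sup_{B'_{D/8}}\big|r^sD^2u^\pm+\frac2pA\big|\to0$ as $t\to T$.*

*Proof.* We use a nonlocal growth argument in the style of Silvestre [S]. Fix $e$. By (6.4), $0\le m^\pm\le M_0$ for some $M_0$. Let $\psi=\psi_0(|x|/D(t))$, where $\psi_0$ is smooth and nondecreasing, equals $0$ on $[0,\frac18]$, and equals $M_0+2$ on $[\frac14,\infty)$. Taking extrema over both signs and over $|x|\le D/2$, set
$$\overline m=\limsup_{t\to T}\max(m-\psi),\qquad\underline m=\liminf_{t\to T}\min(m+\psi).$$
Then $0\le\underline m\le\overline m\le M_0$. By polarization, it suffices to show that $\Theta:=\overline m-\underline m$ is zero.

Let $v_1=\overline m+\psi-m$ and $v_2=m+\psi-\underline m$. Then $v_1+v_2\ge\Theta$, each $v_i$ is at least $2$ for $|x|\ge D/4$, and
$$\liminf_{t\to T}\min v_i=0.\tag{6.6}$$
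Since $\psi_t\ge0$, (6.2) and (L2) give
$$\partial_tv_i-\mathcal Lv_i\ge-\mathcal E(t)\ \text{ on }B'_{D/4},\qquad\mathcal E(t)=\frac{CR^{-\delta}}{T-t}.$$
The function $\mathcal E$ is integrable up to $T$.

Fix $\eta\in(0,1)$. Take $t_0$ so close to $T$ that $v_i>-\eta$ after time $t_0$ and $\int_{t_0}^T\mathcal E<\eta$. Rescale the variables $x,t$ so that $t_0=0$ and $T=1$, leaving the values of $v_i$ unchanged. The functions
$$\tilde v_i=v_i+\eta(1+t)+\int_0^t\mathcal E$$
are positive and satisfy $\partial_t\tilde v_i-\mathcal L\tilde v_i\ge\eta$. For one of them, which we call $v$, the bounded function
$$J(t)=(\tfrac12-t)_+\int_{B'_1}v^+(x,t)\,dx$$
satisfies $\int_0^1J\ge c\Theta$. Here $J=0$ for $t\ge\frac12$.

Let $\theta'=c_2J-C_3r^{-s}\theta$ with $\theta(0)=0$, where $c_2$ is so small that $\theta\le1$. We claim that $v>\theta\Gamma$. A first contact must occur in $B'_{D/4}$. At that point (L3) gives
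$$\theta'\Gamma\ge\eta-Cr^{-s}\theta\Gamma+\mathcal L(v-\theta\Gamma),$$
and the last term is nonnegative by (L1).

If $t\le\frac12$ and $|x|\le\rho/8$, then (L1) bounds the last term below by $c\Gamma(x)(J-C\theta)$. In all other cases $c_2J\Gamma<\eta$, provided $t_0$ was close enough to $T$, because $\rho$ is then large for $t\le\frac12$. Either way we reach a contradiction, for $c_2$ small and $C_3$ large independently of $\eta$. This proves the claim.

Since $\int_0^1r^{-s}dt<\infty$, we have $\theta\ge c\Theta$ on $[\frac12,1)$. As $D(t)\to0$, the claim and (6.6) give $c\Theta\le3\eta$. So $\Theta=0$. ∎

### 6.4 Nondegeneracy

The errors in (6.2) involve the largest curvature. To show that $A>0$, we need errors proportional to the smallest one. Lemma 4.1 provides this for the far field.

**Proposition 6.4.** *The matrix $A$ is positive definite.*

*Proof.* Now let $\rho=R^{1/n}r$, which decreases in time. Put
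$$\varphi(X,t)=c_3\,r^{-s}(1+R^{-\delta/2})\big(1+|X|^2/\rho^2\big)^{-N},\qquad0<c_3\le1.$$
By (4.2), we can fix $N$ so large that $\kappa_{\min}>\varphi$ wherever $|X|\ge D/8$, for all $t$ near $T$. Take $t_0$ near $T$, and then $c_3$ so small that $\kappa_{\min}>\varphi$ at time $t_0$. We show that this inequality persists. Evaluating it over $x=0$ then gives $A>0$. The constants below do not depend on $t_0$ or $c_3$.

Consider a first contact. It occurs in $B_{D/8}$. Scale so that $r=1$ at that time. Use coordinates in which the contact point lies on the upper graph over $x=0$, with $Du^+(0)=0$. Let $e$ be a principal direction there for the least curvature $\kappa$.

Write $\varphi^\pm$ for the restrictions of $\varphi$ to the two graphs. Up to the contact time we have $\mu^\pm\ge\kappa_{\min}\ge\varphi^\pm$. At contact, $\mu^+(0)=\varphi^+(0)=\kappa$. On $B'_\rho$,
$$|D^2u^\pm|\le\varepsilon:=CR^{-2},\qquad\Sigma=2+O(R^{-\delta}),\qquad|D\varphi^\pm|+|D^2\varphi^\pm|+|\varphi^-(0)-\kappa|\le C\kappa/\rho.$$
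By (3.4) and the contact condition,
$$H_{ee}\le\partial_t\mu^+\le\partial_t\varphi^+\le\kappa\big(s/p-cR^{-\delta/2}+C/\rho\big).\tag{6.7}$$
We bound $H_{ee}$ from below using (3.3), with this $\rho$ and with $l=\kappa^{1/\alpha}$.

*The $G$-term.* It equals $G_{ee}-\kappa G_y$. By Lemma 3.1 and $Du^+_e(0)=-\kappa e$, Lemma 4.1 applies with $M=C$. By (4.2), $\log(\rho/l)\le C\log R$. So this term is at least $-C\kappa\rho^{-p}\log R\ge-C\kappa/\rho$.

*The $\Sigma$-terms.* We have $-\partial_yk_1(z,\Sigma)\ge0$ and $\mu^-(z)\ge\kappa-C\kappa(1+|z|)/\rho$. Also $\int k_2(z,\Sigma)\,dz\le C/\rho$. By (6.3), these terms are at least $\kappa(s/p-CR^{-\delta}-C/\rho)$.

*The linear $\Delta$-term.* Put $I=\int k_1(z,\Delta)(\mu^+-\varphi^+)\,dz\ge0$. The computation used for (L2) shows that this term is at least $2I-C\kappa/\rho$.

*The quadratic $\Delta$-term.* Write $z=\tau\vartheta$ with $|\vartheta|=1$, and let $\hat k(\tau)=k_1(\tau\vartheta,\Delta(\tau\vartheta))$. This function is nonincreasing in $\tau$, and $|\partial_yk_1(z,\Delta)|\le C\varepsilon\tau|\hat k'(\tau)|$. Concavity gives $(u^+_{e\vartheta})^2\le\varepsilon\mu^+$. Hence
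$$\Delta_e^2\le\varepsilon\tau\int_0^\tau\mu^+(\xi\vartheta)\,d\xi.$$
By Fubini's theorem, the term is bounded in absolute value by
$$C\varepsilon^2\int_{S^{n-2}}\int_0^\rho\mu^+(\tau\vartheta)\,\Xi(\tau)\,d\tau\,d\vartheta,\qquad\Xi(\tau)=\int_\tau^\rho|\hat k'(\xi)|\,\xi^n\,d\xi.$$
By (3.1), $\Xi\le C\tau^{-s}$. We also have $\Xi\le C\rho^n\tau^{n-2}\hat k(\tau)$. For $\tau\ge1$ this follows from the monotonicity of $\hat k$, and for $\tau\le1$ from $\hat k\ge c\tau^{-n-s}$.

Split $\mu^+=\varphi^+ +(\mu^+-\varphi^+)$. Use the first bound on $\Xi$ for the first part and the second bound for the second part. The term is then at most
$$C\varepsilon^2\rho\kappa+C\varepsilon^2\rho^nI\le C\kappa/\rho+I .$$

Adding the four estimates gives $H_{ee}\ge\kappa(s/p-CR^{-\delta})$, because $1/\rho\le R^{-\delta}$. For $t_0$ close to $T$ this contradicts (6.7). ∎

## 7. Proofs of Theorem B and Corollary C

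**(c) implies (a).** Let $\varepsilon_*$ be given by Lemma 5.3 with $L=L_0$, and restart the flow at the time in (c). Then Propositions 6.2, 6.3 and 6.4 apply.

Put $D_1=D(t)/8$, so that $D_1^2$ is a constant multiple of $R^{-\delta}r^p$. On $B'_{D_1}$ we have $r^{s-1}|Da|^2\le CR^{-\delta}$. Therefore
$$D^2(a^p)=p\,a^sD^2a+ps\,a^{s-1}Da\otimes Da=-2A+o(1).$$
Also $|b|^p\le CR^{-p\delta}r^p=o(D_1^2)$.

Apply Lemma 5.2 with $L=c_*R$. Its error is $O(R^{-2\delta}r^p)=o(D_1^2)$. For $|x|\le D_1$ and $|y|^p\le D_1^2$ we obtain
$$T-U(x,y)=\langle Ax,x\rangle+|y|^p+f_t(x)+o(D_1^2),$$
where $f_t$ is affine.

Since $U(0)=T$, we have $f_t(0)=o(D_1^2)$. For $\theta\in(0,1)$, the inequality $U\le T$ on $\{|x|=\theta D_1,\ y=0\}$ gives $\theta D_1|Df_t|\le C\theta^2D_1^2+o(D_1^2)$. Hence $|Df_t|=o(D_1)$, and $f_t$ can be absorbed in the error. Given $(x,y)\neq0$ near $0$, choose $t$ with $D_1^2=\max(|x|^2,|y|^p)$. This proves (1.1).

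**(a) implies (b).** This is immediate from (1.1), since $\frac12<\frac1p$.

**(b) implies (c).** Normalize so that $w(K_t)=2$ and $K_t\subset\{|y|\le1\}$. Since $K_t-K_t\supset \overline B_2$, the body contains a vertical segment of length $2$. The disc in (b) lies in the slab, so its projection contains a ball of radius $L_*$.

Take convex combinations of the segment and the disc, with weight $L_*^{-1/2}$ on the disc. They show that $K_t$ contains a translate of $(1-2L_*^{-1/2})E_{\sqrt{L_*}}$. Lemma 5.1 gives $T-t\ge1-CL_*^{-s/4}$. This is (c) if $L_*$ is large. ∎

**Proof of Corollary C.**

(1) Under (1.1), $(T-t)/(w(K_t)/2)^p\to1$. So (c) holds with strict inequality at some time. By Proposition 3.2 this is an open condition. Sufficiently oblate ellipsoids satisfy (b) at $t=0$.

(2) In the plane, the failure of (b) means that $\operatorname{diam}K_t<2L_*w(K_t)$ for all $t$. Now use (3.6).

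(3) Call $K$ round if $(K_t-X_0)/r$ converges to a ball in the Hausdorff distance. Suppose that $K$ is round, $t$ is near $T$, and $K'$ is close to $K$. Then a translate of $K'_t/r$ is Hausdorff close to a ball. By Lemma 3.1 and interpolation it is close in $C^{2+\alpha/2}$. For $s>s_*(n)$, [CN2, Theorem A] shows that $K'$ is round.

So the round bodies and the bodies that shrink to flat points form disjoint open sets. They cannot cover a path of ellipsoids that joins a ball to a very oblate one. ∎
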